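\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}_2}
\newcommand{\CPb}{\overline{\mathbb{CP}}_2}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ob}{\mathcal H}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}
\title{Existence of Anti-Self-Dual Metrics on the\\ Del Pezzo Surface of Degree Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\subsection{Motivation}

A metric on an oriented 4-manifold is \emph{anti-self-dual} if its self-dual Weyl curvature $W_+$ vanishes. On a compact manifold of signature $\tau$,
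\begin{equation}\label{weyl}
\int |W|^2\,d\mu=-12\pi^2\tau+2\int|W_+|^2\,d\mu ,
\end{equation}
so these metrics minimize the Weyl functional. Taubes \cite{T} proved that every compact oriented 4-manifold carries one after connected sum with enough copies of $\CPb$. His theorem does not say how many copies are needed, and the answer is unknown even for $\CP$.

The manifold $\CP\#k\CPb$ has no anti-self-dual metric for $k\le1$, by (\ref{weyl}) and Kuiper's theorem. Such metrics were constructed for $k\ge14$ by LeBrun and Singer \cite{LS2} and by Kim, LeBrun and Pontecorvo \cite{KLP}. Rollin and Singer \cite{RS} lowered the bound to $k\ge10$ using scalar-flat K\"ahler metrics. To our knowledge this is the best published result.

Scalar-flat metrics cannot go further. Since $b_+=1$, the Weitzenb\"ock formula shows that an anti-self-dual conformal class of non-negative Yamabe constant on $\CP\#k\CPb$ contains a scalar-flat K\"ahler metric \cite{L0}, and this forces $c_1^2=9-k<0$. The range $2\le k\le8$ is of particular interest, because these manifolds underlie del Pezzo surfaces and carry Einstein metrics of positive scalar curvature. LeBrun \cite{L15} has asked whether those Einstein metrics minimize the Weyl functional. In this article we construct anti-self-dual metrics on one of them.

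\subsection{Outline}

\noindent{\bf Main Theorem}~~{\em The manifolds $\CP\#7\CPb$ and $\CP\#9\CPb$, with their standard smooth structures, admit anti-self-dual metrics.}

\medskip
The metrics come from gluing Eguchi--Hanson spaces into a conformally flat orbifold with large orbifold fundamental group. That strategy was used for definite manifolds by LeBrun \cite{L04} and LeBrun--Maskit \cite{LM}. Here the orbifold needs positive Euler characteristic, and the gluing is obstructed. The argument runs as follows.

\begin{description}
\item[\S\ref{three}] We construct symmetric hyperbolic 3-manifolds $N$ whose geodesic boundary, a surface $\Sigma$ of genus 2, has a very wide collar.
\item[\S\ref{four}] We replace neighborhoods of six fibers of the scalar-flat K\"ahler surface $\Sigma\times S^2$ by copies of $N\times S^1$. From this we obtain a conformally flat orbifold whose resolution is $\CP\#7\CPb$.
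\item[\S\ref{def}] As the collar widens, the obstructions converge to explicit tensors on $\Sigma\times S^2$. Using them, we show by a winding number argument that the obstruction vanishes for a suitable choice of complex structure on the Eguchi--Hanson space.
\end{description}

The construction is equivariant, and the smallest orbit at which we can blow up further has two points. For this reason we do not obtain $k=8$. The cases $2\le k\le6$ are also not settled here.

\subsection{Notation and Conventions}\label{not}

Let $D$ be the linearization of $g\mapsto W_+(g)$. At an anti-self-dual metric with Ricci tensor $r$, its adjoint is, up to a constant,
\[
(D^*U)_{bd}=\nabla^a\nabla^cU_{abcd}+\tfrac12r^{ac}U_{abcd},\qquad U\in\Gamma(S^2_0\Lambda^+).
\]
This operator has injective symbol, and $D^*U$ is symmetric, trace-free and divergence-free, even when $U$ is a distribution. If $U$ has the conformal weight of a Weyl tensor, then both the equation $D^*U=0$ and the norm $\|U\|_{L^2}$ are conformally invariant.

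We write $\Ob(X)$ for the space of $L^2$ solutions of $D^*U=0$ on $X$. Deleting a point does not change this space, because no non-zero element of $H^{-2}(\R^4)$ is supported at a point. Tensors on an orbifold are understood as invariant tensors in uniformizing charts. A \emph{node} is an orbifold point modelled on $\R^4/\pm1$. To \emph{resolve} it is to replace a neighborhood by the disc bundle of Euler number $-2$ over $S^2$.

We use two known facts about $\Ob$.

\begin{propn}{\rm\cite[\S4]{LM}}\label{ale}
The Eguchi--Hanson metric, and the Burns metric on the blow-up of $\mathbb C^2$, have $\Ob=0$.
\end{propn}

\begin{propn}{\rm\cite[Theorem 2.7 and the following Example]{LS1}}\label{ruled}
Let $\Sigma\times S^2$ be the product of a closed oriented surface of curvature $-1$ and the unit sphere. Then $\Ob(\Sigma\times S^2)$ is $3$-dimensional, and the rotations of $S^2$ act on it by the adjoint representation.
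\end{propn}

\subsection{A Symmetric Handlebody}\label{curve}

Let $\Sigma$ be the genus 2 curve $y^2=x^6+ax^3+1$, where $a\ne\pm2$. It has automorphisms
\[
c(x,y)=(e^{2\pi i/3}x,y),\qquad \iota(x,y)=(1/x,\,y/x^3),\qquad h(x,y)=(x,-y).
\]
They generate $A=S_3\times\langle h\rangle$, where $S_3=\langle c,\iota\rangle$. The quotient $\Sigma/A$ is a sphere with four cone points, whose stabilizers are generated by $\iota$, $\iota h$, $h$ and $c$. The involution $\iota$ has two fixed points, which lie over $x=1$ and are exchanged by $h$. Every $A$-invariant complex structure on $\Sigma$ is of the above form for some $a$.

Take $a>2$ for the moment. In the ball bounded by the $x$-sphere, join the six branch points in pairs by three symmetric arcs, lying just beneath the rays $x^3<0$. The double cover of the ball branched along these arcs is a handlebody $H$ with boundary $\Sigma$, and $A$ acts on it. It consists of two $S_3$-invariant balls joined by three 1-handles, and each transposition rotates one handle about its core. The quotient $H/\iota$ is a solid torus, and the branch set of $H\to H/\iota$ is a single arc $\alpha_H$.

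\section{Hyperbolic Manifolds with Wide Collars}\label{three}

\subsection{Circle Packings}

We will obtain $N$ by surgery on a link in $H$. The links are the fully augmented links of Agol and D.~Thurston, as described in \cite{P} and adapted to other surfaces in \cite{FPS}. Fine links were used to prescribe geometric limits in \cite{K,PS,FPS}. Here we also have to control the symmetry and the quotient by $\iota$.

\begin{defn}
An $A$-invariant link in $H$ or $\Sigma\times[0,1]$ is \emph{admissible} if it consists of
\begin{description}
\item[(a)] knots, each of which is $A$-invariant and reversed by $\iota$; and
\item[(b)] the boundaries of disjoint discs which $A$ permutes freely.
\end{description}
The discs are allowed to meet the knots.
\end{defn}

\begin{lemma}\label{layer}
There is a sequence of admissible links in $\Sigma\times[0,1]$ whose complements $T_n$ are hyperbolic of finite volume with totally geodesic boundary, with the following properties. Both boundary components carry the same marked hyperbolic structure $\Sigma_n$. The $\Sigma_n$ stay in a compact subset of Teichm\"uller space. The widths of the boundary collars tend to infinity.
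\end{lemma}

\begin{proof}
Present $\Sigma/A$ as a square in which two opposite sides are identified and each of the other two is folded in half. Put the cone points of $\iota$ and $\iota h$ at the two fold points, and the other cone points at the vertices. For large odd $n$, subdivide into $n^2$ small squares. The fold points are then midpoints of edges.

Choose a diagonal in each small square. At each end of the diagonal, join the midpoints of the two adjacent sides by a segment. The segments form an arc between the two fold points, together with some disjoint closed curves. If there is a closed curve, then some square contains segments of two different components, one of them closed. Changing the diagonal of that square merges the two. We may therefore choose the diagonals so that the segments form a single simple arc.

A loop around this arc is also a loop around the other two cone points, so its monodromy $hc^{\pm1}$ has order 6. The involutions at the ends of the arc therefore generate $A$. Hence the preimage of the arc is one $A$-invariant simple closed curve $\gamma\subset\Sigma$, and $\iota$ reverses it.

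The squares and diagonals lift to an $A$-invariant triangulation of $\Sigma$ with vertex degrees at most 12. By the Koebe--Andreev--Thurston theorem, it is the nerve of a circle packing for a unique hyperbolic metric $\Sigma_n$. The radii are bounded above, since the area is $4\pi$. Adjacent radii are uniformly comparable, by the ring lemma \cite{RoS}. The simplicial map from the fixed square-tiled surface to the geodesic triangulation of $\Sigma_n$ is therefore uniformly quasiconformal. So the $\Sigma_n$ stay in a compact set, and equicontinuity of these maps shows that the radii tend to zero uniformly.

Regard $\Sigma_n$ as the conformal boundary of $\Sigma_n\times[0,\infty)$, with metric $d\rho^2+\cosh^2\!\rho\,g_{\Sigma_n}$. Remove the half-spaces bounded by the circles of the packing and by the dual circles through the points of tangency. This creates white and black faces respectively, meeting at right angles, and the black faces are ideal triangles. Double along the white faces. Each black triangle becomes a totally geodesic thrice-punctured sphere. Glue together the two such spheres belonging to each square, matching the cusps on the diagonal and without a half-twist.

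The result is a complete manifold $T_n$ with two geodesic boundary components. As in \cite{P,FPS}, it is the complement in $\Sigma\times[0,1]$ of $\gamma\times\{\frac12\}$ and of one small circle for each square, encircling its two segments. This link is admissible. All the removed half-spaces recede to infinity as $n\to\infty$, so the collar widths tend to infinity.
\end{proof}

\subsection{Closing Up}

\begin{lemma}\label{lower}
Some admissible link in $H$ has a complement $L$ which is hyperbolic of finite volume with totally geodesic boundary.
\end{lemma}

\begin{proof}
Give $H$ the convex cocompact metric with conformal boundary $\Sigma_n$. Near infinity it has the form
\[
d\rho^2+\tfrac14e^{2\rho}\bigl(g_{\Sigma_n}+O(e^{-2\rho})\bigr),
\]
with corresponding estimates on derivatives. These are uniform in $n$ by compactness. A boundary collar of $T_n$ has the same form.

Fix a large $R$, and take $n$ so large that the collars are wider than $R+1$. Replace the part $\rho\le R$ of one collar by the corresponding compact part of $H$, interpolating the metrics on $R\le\rho\le R+1$. This gives $L=H\cup_\Sigma T_n$ a complete finite-volume metric with geodesic boundary and curvature $-1+O(e^{-2R})$. The double of $L$ is thus irreducible, atoroidal and not Seifert fibered, and Thurston's hyperbolization theorem applies.
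\end{proof}

\begin{thm}\label{N}
There is a sequence of compact hyperbolic $3$-manifolds $N_n$ with totally geodesic boundary $\Sigma$, each with an isometric action of $A$ extending the action on $\Sigma$, such that:
\begin{description}
\item[(i)] the boundary metrics converge, and the collar widths tend to infinity;
\item[(ii)] $N_n/\iota$ is diffeomorphic to $H/\iota$ relative to the boundary, and its branch set is an arc homotopic to $\alpha_H$ with endpoints fixed.
\end{description}
\end{thm}

\begin{proof}
Put $N_n^\circ=L\cup_\Sigma T_n$. This is the complement of an admissible link in $H$. Both pieces are acylindrical, so $N_n^\circ$ is again hyperbolic with geodesic boundary. Its double is $L\cup DT_n\cup L$, where $DT_n$ is the double of $T_n$ along its outer boundary. We first prove (i) for $N_n^\circ$.

The cover of the double corresponding to $\pi_1(DT_n)$ is geometrically finite, and each component of its conformal boundary lies in the image of the skinning map of $L$. Thurston's bounded image theorem says that the skinning map of a finite-volume hyperbolic manifold with closed geodesic boundary has relatively compact image (see \cite{K}). In the metric of Lemma \ref{layer}, the corresponding conformal structure is $\Sigma_n$, which also stays in a compact set. By Ahlfors--Bers theory, the two representations of $\pi_1(DT_n)$ are conjugate by homeomorphisms $f_n$ of the sphere at infinity with uniformly bounded dilatation.

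In each picture, fix a plane covering the outer boundary surface, and normalize $f_n$ at three points of its boundary circle. The $f_n$ then form a normal family. In particular, the boundary metrics of the $N_n^\circ$ stay in a compact set.

In the metric of Lemma \ref{layer}, every other plane covering either boundary component of $T_n$ cuts off a disc at infinity, and the diameters of these discs tend to zero uniformly. In the double of $N_n^\circ$, any other lift of $\partial N_n^\circ$ is either a translate of the fixed plane under $\pi_1(DT_n)$, or lies behind a lift of $\partial DT_n$. In both cases its circle at infinity lies in the image under $f_n$ of one of these small discs. By equicontinuity, the other lifts leave every compact set. Since $\partial N_n^\circ$ has bounded diameter, its collar width tends to infinity.

Now fill the cusps equivariantly. First perform $1/m$ surgery on the circles of type (b). This is a twist along discs disjoint from the axis of $\iota$. It gives back $H$ with the same involution, and with new knots of type (a). Next fill each such knot along $\mu+2m'\lambda$, where $\mu$ is its meridian and $\lambda$ a longitude. The group $A$ acts on the boundary torus by translations and $\pm1$, so the action extends over the filling. By the Montesinos trick \cite{M}, the quotient by $\iota$ changes only inside a ball, where two strands of the branch arc acquire $m'$ full twists. This proves (ii).

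For each $n$, take $m$ and then $m'$ large. By Thurston's Dehn filling theorem, the filled manifold $N_n$ is hyperbolic, and its boundary metric and collar are as close as we like to those of $N_n^\circ$. The metric can be taken $A$-invariant, by \cite{DL} applied to the double. Passing to a subsequence and applying equivariant isotopies gives (i).
\end{proof}

\section{Conformally Flat Orbifolds}\label{four}

\subsection{The Construction}\label{con}

Let $N$ be one of the $N_n$, with collar width $R>3$. The product of $N$ with a circle of length $2\pi$ is conformally flat. On the collar,
\begin{equation}\label{merc}
\operatorname{sech}^2\!\rho\,\bigl(d\rho^2+\cosh^2\!\rho\,g_\Sigma+dt^2\bigr)
=g_\Sigma+\operatorname{sech}^2\!\rho\,(d\rho^2+dt^2).
\end{equation}
The right side is the product metric on $\Sigma\times S^2$, in Mercator coordinates with pole at $\rho=\infty$.

Use these coordinates at each of the six vertices $\pm e_1,\pm e_2,\pm e_3\in S^2$ of the octahedron. The six discs $\rho\ge1$ have radius less than $\pi/4$, so they are disjoint. Let $B$ be the complement of their interiors. Over each disc, replace its product with $\Sigma$ by $(N-\{\rho<1\})\times S^1$. By (\ref{merc}), this gives a closed conformally flat manifold
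\[
Y\cong(\Sigma\times B)\cup(N\times\partial B)=\partial(N\times B).
\]
It contains the complement in $\Sigma\times S^2$ of the six regions $\rho\ge R$, and we give it the complex orientation there.

The rotation group $S_4$ of the octahedron permutes the three coordinate axes. This gives a homomorphism $S_4\to S_3$, whose kernel $V$ consists of the identity and the half-turns about the axes. We identify $\iota$ with the transposition fixing the third axis. Let $S_4$ act on $B$ by rotations and on $N$ through $S_3$, and let $h$ act on $N$ alone. Then $G=S_4\times\langle h\rangle$ acts conformally on $Y$. Set
\[
O=Y/G.
\]

Two points of $O$ will matter. The first is the image $p$ of $(z_0,e)$, where $\iota z_0=z_0$ and $e=(e_1+e_2)/\sqrt2$. It is a node. The second is the image $p'$ of a pair consisting of a fixed point of $c$ and the center of a face. It is an isolated singular point with group $\Z_3\subset U(2)$.

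The orbifold $B/S_4$ is a disc with cone points of orders 2 and 3. Its group is $\Pi=\langle\sigma,\nu\mid\sigma^2,\nu^3\rangle$, with boundary loop $\sigma\nu$. Let $\tilde B$ be its universal cover, and let $\Pi'$ be the kernel of $\Pi\to\Z_3$. Then $B'=\tilde B/\Pi'$ is a disc with three cone points of order 2. Their generators $\sigma_j=\nu^j\sigma\nu^{-j}$, for $j=0,1,2$, map to the three transpositions of $S_3$. Put
\[
X_N=\partial(N\times\tilde B)/\Pi'.
\]
This is a six-fold orbifold cover of $O$. Its only singularities are six nodes, two over each cone point of $B'$, and they form the preimage of $p$. The preimage of $p'$ consists of two smooth points.

Let $M_N$ be the manifold obtained by resolving the six nodes. It is an orbifold cover of the orbifold $\hat O$ obtained from $O$ by resolving $p$.

\subsection{The Diffeomorphism Type}

As a smooth manifold, $M_N$ also makes sense with $H$ in place of $N$.

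\begin{lemma}\label{MH}
$M_H$ is diffeomorphic to $\CP\#7\CPb$.
\end{lemma}

\begin{proof}
The orbifold $X_H$ is the boundary of $(H\times\tilde B)/\Pi'$. We decompose the latter using the two balls and three handles of $H$.

Each ball contributes a boundary sum of three copies of $(B^3\times B^2)/\Z_2$. Its boundary is the connected sum of three copies of the orbifold $S^4/\Z_2$, which has two nodes.

The handles contribute $[0,1]\times E$. Here $E$ is an orbifold disc bundle over the connected three-fold cover $B''\to B'$ defined by the permutation of the handles. Over each cone point of $B'$ lie one cone point and one ordinary branch point. So $B''$ has three cone points, and its underlying surface has Euler characteristic 0. Thus $E$ is connected and consists of three cones $B^4/\pm1$ joined by three 1-handles.

Attach the products of $[0,1]$ with the cones first. This joins the six copies of $S^4/\Z_2$ in pairs at a node, and each pair is again $S^4/\Z_2$. The boundary is now
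\[
3(S^4/\Z_2)\,\#\,2(S^1\times S^3).
\]
The resolution of $S^4/\Z_2$ is $2\CPb$, so this resolves to $6\CPb\#2(S^1\times S^3)$.

The three 1-handles of $E$ give surgeries on three loops. The loop of a handle joining the $i$th and $j$th cones runs through the $i$th neck and returns through the $j$th. Two of the handles connect the three cones in a tree, and their loops form a free basis of the fundamental group. Homotopic links in a 4-manifold are isotopic, so these two surgeries remove the $S^1\times S^3$ summands. The third is a surgery on a loop in $6\CPb$, and adds an $S^2$-bundle over $S^2$ as a summand. For either bundle the result is $\CP\#7\CPb$.
\end{proof}

\begin{propn}\label{MN}
$M_N$ is diffeomorphic to $\CP\#7\CPb$.
\end{propn}

\begin{proof}
The boundary loop of $B'$ is $\sigma_0\sigma_1\sigma_2$. It has the same image in $S_3$ as $\sigma_1$, and we may call this image $\iota$. The simple loop $\sigma_0\sigma_1\sigma_2\sigma_1^{-1}$ therefore has trivial monodromy. It bounds a disc containing two cone points, and outside that disc the monodromy group is $\langle\iota\rangle$. Hence
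\[
M_N=\bigl(Z_N-(F\times B^2)\bigr)\cup P,
\]
where $P$ does not depend on $N$, where $Z_N$ is the minimal resolution of
\[
\bigl((\Sigma\times B^2)\cup(N\times S^1)\bigr)/(\iota,-1),
\]
and where $F=\Sigma\times\{b\}$ with $b\ne0$. This description involves only the pair $(N,\iota)$, which is determined by the branch arc in the solid torus. By Theorem \ref{N}(ii) and Lemma \ref{MH}, it suffices to show that a crossing change of the arc does not alter $Z_N$ together with its parametrized, framed surface $F$.

Rotation of $B^2$ and $S^1$ gives a circle action on $Z_N$. Its generator is transverse to $F$ and defines the framing. The orbit space is a solid torus, whose boundary is the fixed torus. Each exceptional sphere joins the fixed torus to an isolated fixed point. So the orbits with isotropy $\Z_2$ form a copy $\alpha$ of the branch arc whose endpoints lie in the \emph{interior} of the orbit space (cf.\ \cite{F}). The surface $F$ is a branched double cover of a boundary-parallel torus $T$, which crosses $\alpha$ once near each end.

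Let $N'$ be obtained by changing a crossing in a small ball $\beta$. Change coordinates in the orbit space by an isotopy, supported near $\alpha$, which retracts one end of $\alpha$ along itself until both strands have left $\beta$. The torus $T$ is pushed ahead of the endpoint, and grows a thin finger along the vacated part of the arc. Do the same for $N'$.

The two circle manifolds, with their surfaces, now agree outside the preimage of $\beta$. Over $\beta$ both are $\beta\times S^1$, and the identification extends because every map $\partial\beta\to S^1$ is null-homotopic. We thus have one circle manifold containing two surfaces $F$ and $F'$. They lie over tori whose fingers differ by one crossing.

Multiplying $F$ by $e^{i\phi}$, for a real function $\phi$ on $T$, is an isotopy. In this way we can put the sheets of $F$ over one strand of the finger in $\beta$ at the angles $0,\pi$, and those over the other strand at $\pm\pi/2$. Passing the finger through itself then lifts to an isotopy of $F$. The resulting surface and $F'$ lie over the same torus, and differ by a map $T\to S^1$ which equals 1 outside a disc. Such a map is null-homotopic, so the surfaces are isotopic.

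These isotopies keep the surface transverse to the circle action, so they preserve the framing. The two parametrizations differ only on a disc, and so are isotopic too.
\end{proof}

\section{Deformation Theory}\label{def}

\subsection{Computing the Obstruction Space}

Let $Y_n$ and $O_n$ be built from $N_n$. We regard elements of $\Ob(O_n)$ as $G$-invariant tensors on $Y_n$. Let $\Omega\subset Y_n$ be the fixed region obtained from $\Sigma\times S^2$ by deleting the six regions $\rho>3$. The first step is to show that the obstructions cannot concentrate inside the pieces $N_n\times S^1$.

\begin{lemma}\label{est}
There is a constant $C$, independent of $n$, such that
\[
\|U\|_{L^2(Y_n)}\le C\|U\|_{L^2(\Omega)}\qquad\text{for all }U\in\Ob(O_n).
\]
\end{lemma}

\begin{proof}
On the product of a line with a 3-manifold of constant curvature $\kappa$, identify $\Lambda^+$ with the tangent bundle of the 3-manifold. Then $U$ becomes a trace-free symmetric tensor $Z(t)$. Put
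\[
(\mathsf CZ)_{ij}=\epsilon_{ikl}\nabla_kZ_{lj},\qquad \xi_j=\nabla_iZ_{ij}.
\]
The operator $\mathsf C$ is formally self-adjoint on all 2-tensors. If $U$ is viewed as a bundle-valued self-dual 2-form, then $D^*$ is $d^-d^*$ plus the Ricci term. For a suitable direction of $t$, the equation $D^*U=0$ thus reads (cf.\ \cite{AV})
\begin{equation}\label{Z}
(\partial_t+\mathsf C)^2Z+\nabla\xi-\kappa Z=0.
\end{equation}
Since $\epsilon_{mij}(\mathsf CZ)_{ij}=\xi_m$, the trace and the skew part of (\ref{Z}) are
\begin{equation}\label{xi}
\dv\xi=0,\qquad(\partial_t+\curl)\xi=0.
\end{equation}

By symmetry it suffices to treat the piece $N_n\times S^1$ at $e_3$, where $\kappa=-1$. The half-turn about $e_3$ acts trivially on $N_n$, so only even Fourier modes in $t$ occur. Let $\chi$ be a cut-off function equal to 0 for $\rho\le1$ and to 1 beyond $\rho=2$. Interior estimates bound $U$ and its derivatives on $1\le\rho\le2$ by a multiple of $b=\|U\|_{L^2(\Omega)}$. All constants below are independent of $n$.

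For compactly supported $\eta$ we have $\|(\partial_t+\curl)\eta\|^2=\|\partial_t\eta\|^2+\|\curl\eta\|^2$. So (\ref{xi}) gives
\[
\|\partial_t(\chi\xi)\|+\|\curl(\chi\xi)\|+\|\dv(\chi\xi)\|\le Cb.
\]
This bounds the non-zero modes of $\chi\xi$ in $L^2$.

The zero mode $\xi_0$ is closed, co-closed, and invariant under $\iota$ and $h$. By Theorem \ref{N}(ii), $H^1(N_n;\R)^\iota$ injects into $H^1(\Sigma;\R)$, where $h$ acts by $-1$. Hence $\xi_0=d\phi$ for a harmonic function $\phi$, which we normalize to have mean zero on $1\le\rho\le2$. Integration by parts and the Poincar\'e inequality on that region give
\[
\|\chi\,d\phi\|\le2\|\phi\,d\chi\|\le Cb.
\]
Thus $\|\chi\xi\|\le Cb$, and the Bochner formula yields $\|\nabla(\chi\xi)\|\le Cb$.

Finally, (\ref{Z}) now shows that
\[
\|(\partial_t+\mathsf C+i)(\partial_t+\mathsf C-i)(\chi Z)\|\le Cb.
\]
On the mode $e^{imt}$, the two factors are $\mathsf C+i(m\pm1)$. Since $\mathsf C$ is symmetric and $m$ is even, each factor is bounded below by 1. Hence $\|\chi Z\|\le Cb$.
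\end{proof}

For $U\in\Ob(O_n)$, define
\[
\mathcal E(U)=(\nabla^*\nabla U)(p)\in S^2_0\Lambda^+_p,
\]
computed in the product metric near $p$. Let $K$ be the canonical bundle of $\Sigma\times S^2$, and let $\mathcal P\subset S^2_0\Lambda^+_p$ be the real 2-plane of real parts of elements of $K^2_p$.

\begin{thm}\label{lim}
If $U_n\in\Ob(O_n)$ has unit $L^2$ norm, then a subsequence of $\mathcal E(U_n)$ converges to a non-zero element of $\mathcal P$.
\end{thm}

\begin{proof}
Give $\Sigma$ the limit metric of Theorem \ref{N}(i), and write it as in \S\ref{curve}. A subsequence of $U_n$ converges smoothly on compact subsets of the complement of the six fibers $\Sigma\times\{v\}$, where $v=\pm e_j$. The limit $U$ is $G$-invariant and lies in $L^2(\Sigma\times S^2)$. By Lemma \ref{est} it is non-zero. We now determine it.

The distribution $D^*U$ lies in $H^{-2}$ and is supported on the six fibers. In codimension 2, normal derivatives of a delta function do not lie in $H^{-2}$. So $D^*U=\sum_v\tau_v\delta_v$, where $\delta_v$ is the delta function of the fiber and $\tau_v$ is a symmetric trace-free tensor distribution along it. The identity $\dv D^*U=0$ forces $\tau_v$ to be tangential and divergence-free. Thus $\tau_v=\operatorname{Re}q_v$ for a holomorphic quadratic differential $q_v$ on $\Sigma$.

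For any holomorphic quadratic differential $q$, the tensor $\operatorname{Re}q$ is tangent to a family of conformally flat product metrics, so $D(\operatorname{Re}q)=0$. Pairing with $U$ gives $\sum_vq_v=0$. By $G$-invariance, $q_{e_j}=q_{-e_j}=:q_j$, the $q_j$ are permuted by $S_3$, and $q_3$ is $\iota$-invariant. The $\iota$-invariant differentials are spanned by $x\,dx^2/y^2$, which is $c$-invariant, and $(1+x^2)\,dx^2/y^2$, whose $c$-translates have sum zero. Therefore
\begin{equation}\label{q}
q_3=\lambda\,(1+x^2)\,\frac{dx^2}{y^2},\qquad\lambda\in\mathbb C.
\end{equation}

We next write down a solution with these sources. Let $w$ be a stereographic coordinate on $S^2$ centered at $e$, and let $w_v$ be its value at $v$. Put
\[
\eta=\sum_vq_v\,\frac{dw}{w-w_v}.
\]
This is a $V$-invariant meromorphic 1-form on $S^2$, with values in the space of holomorphic quadratic differentials on $\Sigma$. The operator $f\mapsto\nabla^wf_{ww}\,dw$ on sections of $K_{S^2}^2$ is elliptic and injective. Its cokernel is given by the conformal vector fields of $S^2$, and none of these is $V$-invariant except zero. So there is a unique $f$ with $\nabla^wf_{ww}=\eta_w$. It is $V$-invariant, and it lies in $W^{1,3/2}\subset L^2$.

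We may regard $f$ as a section $u$ of $K^2=K_\Sigma^2\otimes K_{S^2}^2\subset S^2_0\Lambda^+\otimes\mathbb C$, holomorphic along $\Sigma$. The Ricci tensor has type $(1,1)$, so its contraction with $u$ vanishes. Hence $D^*u$ is a non-zero constant multiple of
\[
\nabla^w\nabla^wf_{ww}=\nabla^w\eta_w=\text{const}\cdot\sum_vq_v\delta_v.
\]
After multiplying $u$ by a non-zero constant, $U-\operatorname{Re}u$ is therefore a $V$-invariant element of $\Ob(\Sigma\times S^2)$. It vanishes by Proposition \ref{ruled}. So $U=\operatorname{Re}u$, and $\lambda\ne0$.

Since the metric is scalar-flat K\"ahler, $\nabla^*\nabla=2\bar\partial^*\bar\partial$ on $K^2$. Thus $(\nabla^*\nabla u)(p)$ is a non-zero multiple of
\[
\partial_w\eta_w\big|_{w=0}=-\sum_v\frac{q_v(z_0)}{w_v^2}.
\]
We can choose $w$ so that $e_1,e_2$ lie at $\pm\tan\frac\pi8$, their antipodes lie at $\mp\cot\frac\pi8$, and $\pm e_3$ lie at $\pm i$. Since $\tan^2\frac\pi8+\cot^2\frac\pi8=6$,
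\[
\sum_v\frac{q_v}{w_v^2}=6(q_1+q_2)-2q_3=-8q_3.
\]
At $z_0$ we have $x=1$ and $y\ne0$, so $q_3(z_0)\ne0$ by (\ref{q}).
\end{proof}

\subsection{Obstructed Gluing}

Unobstructed gluing of anti-self-dual metrics is due to Donaldson--Friedman \cite{DF} and Floer \cite{Fl}, and for orbifolds to LeBrun--Singer \cite{LS2} and Kovalev--Singer \cite{KS}. We need the leading term of the obstruction. The reduction to finite dimensions is in the manner of \cite{T}, and the pairing with the asymptotic term of the Eguchi--Hanson metric parallels Biquard's computation for Einstein metrics \cite{B}.

Let $\mathbb D$ be a closed disc in the 2-sphere of orthogonal complex structures $J$ at $p$ which induce the given orientation. We view each $J$ as an element of $\Lambda^+_p$.

\begin{propn}\label{glue}
Fix $O=O_n$ and a basis $U_1,\dots,U_d$ of $\Ob(O)$. For small $\varepsilon>0$ there are continuous maps $\Phi_\varepsilon:\mathbb D\to\R^d$ such that:
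\begin{description}
\item[(i)] if $\Phi_\varepsilon$ has a zero, then $\hat O$ admits an anti-self-dual metric;
\item[(ii)] $\varepsilon^{-4}\Phi_\varepsilon(J)$ converges uniformly to $c_0\bigl(\mathcal E(U_a)(J,J)\bigr)_{a=1}^d$, where $c_0\ne0$.
\end{description}
The same holds if $\hat O$ is also blown up at $p'$, in its uniformizing chart.
\end{propn}

\begin{proof}
Choose a metric in the conformal class of $O$ which is Euclidean on a chart $\{r<2\}/\pm1$ at $p$. The Eguchi--Hanson metric of scale $\varepsilon$, on the resolution defined by $J$, has K\"ahler potential $r^2-\frac12\varepsilon^4r^{-2}+O(\varepsilon^8r^{-6})$. So it has the form
\[
g_0+\varepsilon^4k_J+O(\varepsilon^8r^{-8}),
\]
where $g_0$ is Euclidean and $k_J$ is the K\"ahler variation with potential $-\frac12r^{-2}$. Multiply its difference from $g_0$ by a fixed cut-off $\chi$, equal to 1 for $r\le\frac12$ and to 0 for $r\ge1$. This gives a metric $g$ on $\hat O$ for which $W_+(g)$ is supported in the fixed annulus $\frac12\le r\le1$. There,
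\begin{equation}\label{err}
W_+(g)=\varepsilon^4D(\chi k_J)+O(\varepsilon^8).
\end{equation}
To blow up at $p'$, insert the Burns metric modulo $\Z_3$ in the same way, at scale $\varepsilon^3$. This adds an error $O(\varepsilon^6)$ in another fixed annulus, and its neck is treated just like the first.

\smallskip\noindent{\em The linear estimate.} Rescale $g$ conformally so that the neck becomes a long, asymptotically round cylinder. The geometry is then uniformly bounded, and we take Sobolev norms in this metric.

On $\R\times S^3$, equation (\ref{Z}) has no non-zero solution $e^{imt}Z_0$ with $m$ real. Indeed, (\ref{xi}) gives $\xi=0$, and $\mathsf C^2\ge3$ on divergence-free trace-free symmetric tensors. By Fourier transform, $D^*:H^2\to L^2$ is bounded below on the cylinder. It therefore has closed range and finite-dimensional kernel on each of the pieces with cylindrical ends. By \S\ref{not}, the kernel is $\Ob(O)$ on the main piece and zero on the others.

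Choose fixed sections $V_a$, supported away from $p$ and $p'$, with $\langle V_a,U_b\rangle=\delta_{ab}$. Patch the estimates on the pieces, using cut-offs which vary slowly along the necks. For small $\varepsilon$ this gives
\[
\|v\|_{H^2}\le C\Bigl(\|D_g^*v\|_{L^2}+\sum_a|\langle v,V_a\rangle|\Bigr),
\]
uniformly in $\varepsilon$ and $J$. Hence the elliptic operator
\[
v\mapsto D_gD_g^*v+\sum_a\langle v,V_a\rangle V_a
\]
has a uniformly bounded inverse from $H^3$ to $H^7$.

\smallskip\noindent{\em The non-linear equation.} Identify the bundles $S^2_0\Lambda^+$ of nearby metrics in the usual way. The contraction mapping theorem gives a unique small solution $v$ of
\begin{equation}\label{kur}
W_+(g+D_g^*v)=\sum_a\Phi^a_\varepsilon V_a,\qquad\Phi_\varepsilon^a=-\langle v,V_a\rangle.
\end{equation}
It satisfies $\|v\|_{H^7}=O(\varepsilon^4)$, depends continuously on $J$, and is smooth by elliptic regularity. This proves (i).

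\smallskip\noindent{\em The leading term.} Let $\psi$ be a cut-off which equals 1 on the main piece and falls to zero in the middle of the necks. Then $\|D_g^*(\psi U_a)\|_{L^2}\to0$. Pairing (\ref{kur}) with $\psi U_a$ and using (\ref{err}) gives
\begin{equation}\label{lead}
\Phi^a_\varepsilon(J)=\varepsilon^4\int_{\frac12\le r\le1}\bigl(D(\chi k_J),U_a\bigr)\,d\mu+o(\varepsilon^4).
\end{equation}

For a K\"ahler surface, $W_+$ is a constant multiple of the scalar curvature times the trace-free part $(J\otimes J)_0$. The variation of $g_0$ with potential $\phi$ changes the scalar curvature by a non-zero multiple of $\Delta^2\phi$. Since $\Delta r^{-2}$ is a non-zero multiple of $\delta_0$, the distribution $Dk_J$ on $\R^4$ is a non-zero multiple of $(J\otimes J)_0\,\Delta\delta_0$. The full distributional pairing of $D(\chi k_J)$ with $U_a$ vanishes, because $D^*U_a=0$. So the integral in (\ref{lead}) is a fixed non-zero multiple of $(\Delta U_a)(0)(J,J)$.

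It remains to compare this Euclidean Laplacian with $\mathcal E$. The product metric is $\varphi^2g_0$, where $\varphi$ is even. It is also harmonic, since both metrics are scalar-flat. The orthonormal components of $U_a$ in the two metrics differ by the factor $\varphi^{-2}$, whose gradient and Laplacian vanish at 0. The connection form of $\varphi^2g_0$ in the coordinate frame vanishes at 0, and its divergence is zero because $\partial_i\partial_j\log\varphi$ is symmetric. So the two Laplacians agree at $p$ up to a positive constant, which proves (ii).
\end{proof}

\subsection{Anti-Self-Dual Metrics on Rational Surfaces}

\begin{thm}\label{orb}
For large $n$, both $\hat O_n$ and its blow-up at $p'$ admit anti-self-dual orbifold metrics.
\end{thm}

\begin{proof}
Let $\pi$ be orthogonal projection onto $\mathcal P$. By Theorem \ref{lim}, there are $\delta>0$ and $\delta_n\to0$ such that, for large $n$ and all $U\in\Ob(O_n)$,
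\[
|\pi\mathcal E(U)|\ge\delta\|U\|,\qquad|\mathcal E(U)-\pi\mathcal E(U)|\le\delta_n\|U\|.
\]
In particular $d=\dim\Ob(O_n)\le2$. Choose the basis $U_a$ so that the $\pi\mathcal E(U_a)$ are orthonormal.

Let $\mathbb D$ be the closed hemisphere centered at the product complex structure. Orthogonal projection to the equatorial plane identifies it with the unit disc $|\zeta|\le1$. The elements of $\mathcal P$ are the quadratic forms $\operatorname{Re}(\lambda\zeta^2)$. After rotating $\zeta$, changing a sign and rescaling, the functions $\mathcal E(U_a)(J,J)$ are therefore within $O(\delta_n)$ of the first $d$ of the two functions $\operatorname{Re}\zeta^2$, $\operatorname{Im}\zeta^2$.

Fix a large $n$, and then a small $\varepsilon$ in Proposition \ref{glue}. If $d=2$, then $\Phi_\varepsilon$ has winding number $\pm2$ on $\partial\mathbb D$, so it has a zero. If $d=1$, it takes both signs and again has a zero. If $d=0$, there is no condition to satisfy.
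\end{proof}

\begin{cor}{\rm\bf(Main Theorem)}
The manifolds $\CP\#7\CPb$ and $\CP\#9\CPb$ admit anti-self-dual metrics.
\end{cor}

\begin{proof}
Pull back the metric of Theorem \ref{orb} along the orbifold covering $M_{N_n}\to\hat O_n$, and apply Proposition \ref{MN}. Blowing up $p'$ blows up its two preimages, which gives the second manifold.
\end{proof}

Together with \cite{RS}, this shows that $\CP\#k\CPb$ is anti-self-dual for $k=7$ and for every $k\ge9$. In particular, at most seven blow-ups are needed in Taubes' theorem for $\CP$.

A del Pezzo surface of degree two is diffeomorphic to $\CP\#7\CPb$ and has a K\"ahler--Einstein metric of positive scalar curvature \cite{Ti}, for which $W_+\ne0$. Equation (\ref{weyl}) therefore gives the following.

\begin{cor}
On $\CP\#7\CPb$, the Weyl functional attains the lower bound $72\pi^2$. Its minimizers have negative Yamabe constant, and the K\"ahler--Einstein metrics are not among them.
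\end{cor}

The expected dimension of the moduli space of anti-self-dual structures on $\CP\#k\CPb$ is $-\frac12(15\chi+29\tau)=7k-37$. This is positive exactly when $k\ge6$, and only two values in that range remain.

\begin{conjecture}
The manifolds $\CP\#6\CPb$ and $\CP\#8\CPb$ admit anti-self-dual metrics.
\end{conjecture}

\end{document}
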